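# The top cohomology of congruence subgroups of Chevalley groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology, in the virtual cohomological dimension, of every congruence subgroup of every simply connected Chevalley group over every number field. If the field has infinitely many units, this cohomology is the top homology of the quotient of the Tits building. Over $\mathbb Q$ and over imaginary quadratic fields, all further classes are induced from cusp forms on groups of type $A_1$, $A_2$ and $B_2$, and we count them exactly. For $\mathrm{SL}_n$ this solves the rational Lee–Szczarba problem for all $n$, all levels and all number rings.

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$ and class number $h_F$. Let $G$ be a split, simply connected, almost simple $F$-group of rank $r$, such as $\mathrm{SL}_{r+1}$ or $\mathrm{Sp}_{2r}$. Let $X$ be the symmetric space of $G(F\otimes\mathbb R)$, let $\mathcal T$ be the Tits building, and put $\mathrm{St}=\widetilde H_{r-1}(\mathcal T;\mathbb Q)$.

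By Borel–Serre [BS], a congruence subgroup $\Gamma\subset G(F)$ has virtual cohomological dimension $\nu=\dim X-r$, and $H^\nu(\Gamma;\mathbb Q)\cong \mathrm{St}_\Gamma$. This gives the *Lee–Szczarba map*
$$\mathrm{LS}\colon H^\nu(\Gamma;\mathbb Q)\longrightarrow \widetilde H_{r-1}(\Gamma\backslash\mathcal T;\mathbb Q).$$
The problem, going back to [LSz], is to compute the source and to decide when LS is an isomorphism.

### Previous results

* For $\Gamma(p)\subset \mathrm{SL}_n(\mathbb Z)$, Lee–Szczarba [LSz] treated $p=3$. Miller–Patzt–Putman [MPP] proved that LS is always onto, and is injective exactly when $p\le5$. Lee–Schwermer [LSc] reduced the case $n=3$ to cusp forms. For $p\ge7$ and general $n$, only bounds were known [MPP, Sch2].
* Pal [P1] proved that LS is an isomorphism, even integrally, for $\Gamma(p)\subset\mathrm{SL}_n(\mathcal O)$ when $\mathcal O$ is Euclidean and its units have index at most $2$ in $(\mathcal O/p)^\times$. She conjectured that the index condition is necessary. Scalamandre [Sca] computed the multiplicity of the finite Steinberg representation in $H^\nu$. Partial symplectic analogues are in [Ca, P2].
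* For $\Gamma=G(\mathcal O)$, the bound $\dim H^\nu\ge(h_F-1)^r$ is due to Church–Farb–Putman [CFP] in type $A$ and to Brück–Himes [BH] in type $C$. Vanishing was known for Euclidean $\mathcal O$ [LSz, BSS, Ge], and in type $A$ when $h_F=1$ and $F$ has a real place [CFP]. For $\mathrm{SL}_n(\mathbb Z)$ itself, Deng [De] recently proved vanishing in a range below $\nu$.
* Abdelnaim [Ab] proved that $H^\nu$ vanishes for $\Gamma_0(p)\subset \mathrm{SL}_n(\mathbb Z)$ when $n\ge(p+14)/6$.

### New results

Let $\Delta$ be the set of simple roots. For $I\subset\Delta$, let $P_I=L_IN_I$ be the standard parabolic. The derived group of $L_I$ is $G_I=\prod_C G_C$, where $C$ runs over the connected components of $I$. Let $I^\perp$ be the set of simple roots that are neither in $I$ nor adjacent to $I$. Put
$$c(G_C)=\varinjlim_{\Gamma} H^{|C|}_{\rm cusp}(\Gamma;\mathbb C),\qquad c_I=\bigotimes_C c(G_C),\qquad c_\emptyset=\mathbb C,$$
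the limit being over congruence subgroups of $G_C(F)$. For $\Theta\subset I^\perp$, the group $P_{I\cup\Theta}(F)$ acts on $c_I$ through the adjoint group of $G_I$.

Call a $P(F)$-module $V$ *smooth* if each vector is fixed by a congruence subgroup. Let $\mathrm{Ind}_P^GV$ be the space of left $P(F)$-equivariant functions $G(F)\to V$ that are right invariant under some congruence subgroup. Define
$$S_I=\mathrm{Ind}_{P_I}^G c_I\Big/\sum_{\alpha\in I^\perp}\mathrm{Ind}_{P_{I\cup\{\alpha\}}}^G c_I .$$
Finally let $\mathcal M=\bigcup_\Gamma\mathrm{Hom}_\Gamma(\mathrm{St},\mathbb C)$, so that $\mathcal M^\Gamma$ is dual to $H^\nu(\Gamma;\mathbb C)$.

**Theorem A.** *There is a $G(F)$-stable filtration $0=\mathcal M_{-1}\subset\mathcal M_0\subset\dots\subset\mathcal M_r=\mathcal M$ with*
$$\mathcal M_m/\mathcal M_{m-1}\cong\bigoplus_{|I|=m}S_I .$$
*For every congruence subgroup $\Gamma$, the inclusion $S_\emptyset^\Gamma\subset\mathcal M^\Gamma$ is dual to* LS*, and*
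$$\dim H^\nu(\Gamma;\mathbb Q)=\sum_{I\subset\Delta}\ \sum_{\Theta\subset I^\perp}(-1)^{|\Theta|}\sum_{g\in P_{I\cup\Theta}(F)\backslash G(F)/\Gamma}\dim c_I^{\,P_{I\cup\Theta}\cap g\Gamma g^{-1}}.\tag{1}$$

**Theorem B.** *We have $c(G)=0$ unless either $F=\mathbb Q$ and $G$ has type $A_1$, $A_2$ or $B_2$, or $F$ is imaginary quadratic and $G$ has type $A_1$.*

**Corollary C.** *If $\mathcal O^\times$ is infinite, then* LS *is an isomorphism for every $G$ and every congruence subgroup. For a nonzero ideal $\mathfrak b$, put $h_{\mathfrak b}=h_F\,[(\mathcal O/\mathfrak b)^\times:\operatorname{im}\mathcal O^\times]$. Then*
$$\dim H^\nu(\Gamma(\mathfrak b);\mathbb Q)=\sum_{I\subset\Delta}(-1)^{|I|}\,h_{\mathfrak b}^{\,r-|I|}\,|(G/P_I)(\mathcal O/\mathfrak b)|.$$
*In particular, $\dim H^\nu(G(\mathcal O);\mathbb Q)=(h_F-1)^r$.*

So the bounds of [CFP, BH] are equalities for these fields. Also, the rational form of Pal's conjecture is false: for $\mathcal O=\mathbb Z[\sqrt2]$ and $p=11$, the index of the units is at least $5$.

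**Corollary D.** *Let $F=\mathbb Q$ and $N\ge3$. Let $s_C$ be the dimension of $H^{|C|}_{\rm cusp}$ for $\Gamma(N)\subset G_C(\mathbb Z)$. Then*
$$\dim H^\nu(\Gamma(N);\mathbb Q)=\sum_{I\subset\Delta}\Big(\frac{\varphi(N)}2\Big)^{r-|I|}|(G/P_I)(\mathbb Z/N)|\prod_{C}\big(s_C+(-1)^{|C|}\big),$$
*where $C$ runs over the components of $I$. For $\Gamma(N)\subset\mathrm{SL}_n(\mathbb Z)$, this dimension $d_n$ satisfies*
$$d_n=b_n+\frac{\varphi(N)}2\sum_{k=1}^{n-1}|\mathrm{Gr}_k((\mathbb Z/N)^n)|\;b_k\,d_{n-k}.$$
*Here $b_1=1$, $b_2=2\,\mathrm{genus}(X(N))-1$, $b_3=1+s_{A_2}$, and $b_k=(-1)^{k-1}$ for $k\ge4$.*

For $N=5$ this gives $d_2,d_3,d_4=11,\ 621,\ 176331$, as in [MPP].

**Corollary E.** *Let $\Gamma_0(p)\subset\mathrm{SL}_n(\mathbb Z)$ be the stabilizer of a line modulo a prime $p$. Then $H^\nu(\Gamma_0(p);\mathbb Q)=0$ for all $n\ge6$ and all $p$. For $n=3,4,5$ the dimensions are $2g_0+s_0$, $g_0+2s_0$ and $s_0$. Here $g_0$ is the genus of $X_0(p)$, and $s_0=\dim H^2_{\rm cusp}(\Gamma_0(p))$ for $n=3$.*

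We make no claim about torsion. The cuspidal terms cannot be removed from the formulas, since they already occur in $H^\nu$ in ranks one and two.

### Method

We compute $\mathcal M^\Gamma=H^r_c(\Gamma\backslash X)$ from the closed strata of the reductive Borel–Serre compactification. In degrees up to the rank, the cohomology of this compactification consists of invariant forms and cusp forms (§§3–5). The invariant forms of positive degree cancel between the strata (§6). The complex that expresses this cancellation is modelled on Franke's complex of compact duals [Fr]. Sections 3 and 4 build on ideas of Borel [Bo] and Zucker [Z1, Z2].

## 2. Notation and quoted results

Coefficients are complex from now on. Write $H_\infty=H(F\otimes\mathbb R)$ for an $F$-group $H$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of $\operatorname{Lie}G_\infty$ at a point $o\in X$ whose Cartan involution preserves the standard Levi subgroups. Let $K$ be the stabilizer of $o$.

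On smooth modules, taking invariants under a congruence subgroup is exact. Hence $\mathrm{Ind}_P^G$ is exact. It is also transitive, and $\mathrm{Ind}(V'\otimes V)=V'\otimes\mathrm{Ind}\,V$ when $V'$ is a smooth module for the larger group.

For a Levi subgroup $L$, let $A_L$ be the identity component of the real points of the $\mathbb Q$-split centre of $\mathrm{Res}_{F/\mathbb Q}L$. Then
$$L_\infty\cdot o=X_L\times A_L,\qquad X_L=\prod_C X_{G_C}\times\mathfrak e_L,$$
where $\mathfrak e_L$ is a Euclidean space on which the central units act cocompactly. By Chevalley's theorem, finite-index subgroups of $\mathcal O^\times$ are congruence subgroups. So products of congruence subgroups of the $G_C$ and of the connected centre are cofinal among congruence subgroups of $L(F)$.

**The compactification** [Z1, GHM]. For neat $\Gamma\subset L(F)$, let $j\colon Y=\Gamma\backslash X_L\to\widehat Y$ be the reductive Borel–Serre compactification. It has one stratum $Y_P$ for each $\Gamma$-class of parabolics $P$. This stratum is a quotient of the space $X_P$ attached to the Levi quotient of $P$, and its closure is its own compactification $\widehat Y_P$. Distinct strata of the same type have disjoint closures.

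In horospherical coordinates $X_L=N_\infty\times A\times X_P$, a point of $Y_P$ has a basis of neighbourhoods that meet $Y$ in sets
$$(\Gamma\cap N)\backslash N_\infty\times\{a: a^\alpha>t\text{ for the simple roots }\alpha\text{ of }A\}\times D,\tag{2}$$
with $D\subset X_P$ a small ball. Every finite open cover of $\widehat Y$ has a partition of unity whose differentials are bounded on $Y$ [Z1, §4].

Put $h(L)=\varinjlim_\Gamma H^*(\widehat Y)$. Then $h(L)^\Gamma=H^*(\widehat Y)$, and the Künneth formula gives
$$h(L_I)=\bigotimes_C h(G_C)\otimes\Lambda\mathfrak e_{L_I}^*.\tag{3}$$

**Exponents.** Let $k$ be a completion of $F$. An irreducible admissible representation of a split reductive group over $k$ is the Langlands quotient of a normalized induction $\mathrm{Ind}(\delta\otimes e^\mu)$, with $\delta$ tempered and $\mu$ real and dominant. Call $\mu$ its *exponent*. We normalize so that the trivial representation has exponent $\rho$. Let $\mathcal P$ be the convex hull of the Weyl orbit $W\rho$.

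We use the following known facts.

* **(F1)** A nontrivial irreducible unitary representation of $G(k)$ has exponent in the interior of $\mathcal P$ [BW, IV.5, XI.3].
* **(F2)** Let $k$ be archimedean, and let $\pi$ be an irreducible admissible representation of $G(k)$ with exponent in the interior of $\mathcal P$. Then for every finite-dimensional $V$, the relative Lie algebra cohomology of $\pi\otimes V$ vanishes in degrees $<r$. This is the vanishing theorem for the class $\Pi_\infty$ [BW, V.3]. It does not require unitarity.
* **(F3)** For archimedean $k$ and tempered $\delta$, the constituents of $\mathrm{Ind}(\delta\otimes e^\mu)$ have exponents in the convex hull of $W\operatorname{Re}\mu$ [BW, IV.4].
* **(F4)** The space of $L^2$ harmonic $V$-valued forms on $Y$ is the $(\mathfrak g,K)$-cohomology of the discrete spectrum tensored with $V$ [BG]. Cuspidal cohomology injects into $H^*(Y;V)$. A harmonic cusp form differs from a compactly supported closed form by the differential of a rapidly decreasing form [Bo, §5].

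By strong approximation, a nontrivial discrete automorphic representation of $G$ is nontrivial at every place. So if $F$ has $s$ archimedean places, (F1), (F2) and the Künneth formula give:

**(F5)** Nontrivial discrete automorphic representations of $G$ contribute no harmonic forms of degree $<sr$.

## 3. An injectivity theorem

**Proposition 3.1.** *Let $\Gamma\subset G(F)$ be a neat congruence subgroup. Let $V$ be an irreducible algebraic representation of $\prod_{\tau\colon F\to\mathbb C}G_{\mathbb C}$. Consider the restriction map $H^q(\widehat Y;j_*V)\to H^q(Y;V)$, where $j_*$ is the underived direct image.*

1. *Every class in its image is represented by an $L^2$ harmonic form.*
2. *It is injective for $q\le r$.*
3. *If $V$ is nontrivial, then $H^q(\widehat Y;j_*V)=0$ for $q<r$.*

*Proof.* (1) Let $\lambda=(\lambda_\tau)$ be the highest weight. A section of $j_*V$ on (2) is a vector of $V^N$. Its pointwise norm is $O(a^{-\lambda})$, which is bounded because $\lambda$ is a nonnegative combination of simple roots.

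Given a Čech cocycle $(v_{i_0\dots i_q})$, take a partition of unity $(\phi_i)$ with bounded differentials. The class on $Y$ is represented by the bounded closed form $\sum v_{i_0\dots i_q}\phi_{i_0}d\phi_{i_1}\cdots d\phi_{i_q}$. This form is $L^2$, so it is cohomologous on $Y$ to its harmonic projection.

Statement (3) follows from (1), (2) and (F5), because $H^*(\mathfrak g,K;V)=0$ for nontrivial $V$. We prove (2) by induction on $r$, so we may use (3) in smaller rank.

*The sheaves $R^qj_*V$.* For $w=(w_\tau)\in\prod_\tau W$, put
$$I(w)=\{\alpha\in\Delta: w_\tau^{-1}\alpha>0\text{ for all }\tau\}.$$
By the theorems of van Est and Kostant, the restriction of $R^qj_*V$ to a stratum of type $I$ is the local system
$$H^q(\mathfrak n_I;V)=\bigoplus_{\ell(w)=q,\ I(w)\supset I}V^I_w .$$
Here $V_w^I$ is the irreducible $L_I$-module of highest weight $w(\lambda+\rho)-\rho$.

For $I\subset I'$, consider the restriction $H^q(\mathfrak n_I;V)\to H^q(\mathfrak n_{I'};V)$. Kostant's highest weight cocycle for $w$ restricts to the corresponding cocycle if $I'\subset I(w)$, and to zero otherwise. So $V_w^I$ maps isomorphically onto $(V^{I'}_w)^{N_I}$ in the first case, and to zero in the second.

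Write $V_w=V_w^{I(w)}$, and let $j_P\colon Y_P\to\widehat Y_P$ be the inclusion. Projection and adjunction define a map
$$R^qj_*V\longrightarrow\bigoplus_{\ell(w)=q}\ \bigoplus_{P\text{ of type }I(w)} j_{P*}V_w .$$
By the previous paragraph it is an isomorphism on stalks.

*A count of roots.* Fix $w\ne1$. Let $\operatorname{supp}w\subset\Delta$ consist of the roots whose reflections occur in a reduced word for some $w_\tau$. Then $\ell(w)\ge|\operatorname{supp}w|$, and $\operatorname{supp}w$ contains the nonempty set $\Delta\setminus I(w)$. We claim that $\operatorname{supp}w$ contains every component $C$ of $I(w)$ such that $V_w$ is trivial on $G_C$.

Let $\alpha\in C$. Then $\langle w_\tau(\lambda_\tau+\rho),\alpha^\vee\rangle=1$ for all $\tau$. So $w_\tau^{-1}\alpha$ is simple, and $\langle\rho-w_\tau\rho,\alpha^\vee\rangle=0$. Now $\rho-w_\tau\rho$ is a strictly positive combination of the roots in $\operatorname{supp}w_\tau$. Hence, if $\alpha$ is adjacent to $\operatorname{supp}w_\tau$, it lies in $\operatorname{supp}w_\tau$. Since $\Delta$ is connected, some root of $C$ is adjacent to $\Delta\setminus I(w)$. The claim follows because $C$ is connected.

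So the components on which $V_w$ is nontrivial have total size at least $r-\ell(w)$. Pass to a finite cover of $Y_P$ that is a product, and apply (3) and the Künneth formula. This gives $H^p(\widehat Y_P;j_{P*}V_w)=0$ for $p+\ell(w)<r$.

Thus the Leray spectral sequence of $j$ has $E_2^{p,q}=0$ whenever $q>0$ and $p+q<r$. No differential enters its bottom row in degrees $\le r$. This proves (2). ∎

## 4. Invariant forms

Let $\mathcal I(L)$ be the space of $L_\infty^0$-invariant forms on $X_L$. These forms are harmonic, and
$$\mathcal I(L_I)=\bigotimes_C\mathcal I(G_C)\otimes\Lambda\mathfrak e_{L_I}^*.$$

**Proposition 4.1.** *There is a canonical injection $\mathcal I(L)\to h(L)$ lifting the de Rham class on $Y$. It is compatible with products. It carries restriction of forms to $X_{L'}\subset X_L$, for a standard Levi $L'$, to restriction to the corresponding closed stratum.*

*Proof.* Define a subcomplex $\mathcal A\subset j_*\Omega^*_Y$ as follows. Near a point of $Y_P$ use the coordinates (2), and put $R=N_\infty A$. A germ belongs to $\mathcal A$ if it is the restriction of a form on $R\times D$ lying in
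$$\mathbb C[\mathfrak a]\otimes\Lambda\mathfrak r^*\otimes\Omega^*(D).$$
Here $\Lambda\mathfrak r^*$ denotes the left invariant forms on $R$, and $\mathbb C[\mathfrak a]$ denotes the polynomials in $\log a$.

Equivalently, the form is $N_\infty$-invariant and its $R$-translates span a finite-dimensional unipotent module. This condition is intrinsic. It persists at nearby strata, because their groups $N$ and $R$ are smaller. The extension of a germ to $R\times D$ is unique.

Right translation by $\mathfrak a$ acts on $\mathbb C[\mathfrak a]\otimes\Lambda\mathfrak r^*$ locally finitely and null-homotopically. Its generalized zero weight space is the polynomial de Rham complex of $\mathfrak a$. Therefore $\mathcal A$ is a resolution of $\mathbb C_{\widehat Y}$. Invariant forms are closed global sections of $\mathcal A$, so they define classes in $\mathbb H^*(\widehat Y;\mathcal A)=H^*(\widehat Y)$. Exterior product of forms gives the compatibility with products.

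Sections of $\mathcal A$ grow polynomially in $\log a$, while the volume density decays exponentially. So $\mathcal A$ maps to the sheaf complex of $L^2$ forms, which is fine. The composite $\mathcal I(L)\to H^*(\widehat Y)\to H^*_{(2)}(Y)$ sends a form to its own class. It is injective, because invariant forms are harmonic and $Y$ is complete.

Finally, let $P=L'N$. Extend a germ at a point of $\widehat Y_P$ as above, and pull it back to $X_{L'}$. By $N_\infty$-invariance this operation commutes with $\Gamma\cap P$. It therefore defines a map of resolutions $\mathcal A|_{\widehat Y_P}\to\mathcal A_{\widehat Y_P}$ of the constant sheaf. On invariant forms it is the usual restriction. ∎

## 5. Cohomology in degree $r$

**Proposition 5.1.** *We have $h^q(G)=\mathcal I^q(G)$ for $q<r$, and $h^r(G)=\mathcal I^r(G)\oplus c(G)$. The summand $c(G)$ lies in the image of $\varinjlim H^r_c(Y)$.*

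*Proof.* By Proposition 3.1, a class of degree $q\le r$ is determined by its restriction to $Y$, and this restriction has an $L^2$ harmonic representative. If $q<r$ or $s\ge2$, the representative is invariant by (F5). So assume $q=r$ and $s=1$.

By (F4), cuspidal classes lift to $H^r_c(Y)$, and hence to $h^r(G)$. They are independent of $\mathcal I^r(G)$, as one sees in $H^r_{(2)}(Y)$. It remains to prove the following. Let $\omega\neq0$ be an $L^2$ harmonic $r$-form orthogonal to the invariant forms and the cusp forms. Then $[\omega]$ does not come from $\widehat Y$.

*Constant terms.* Let $\Pi$ be the automorphic module generated by the coefficients of $\omega$. It is a sum of nontrivial irreducible unitary representations, all with the infinitesimal character of the trivial representation.

Choose a standard parabolic $P=LN$ that is minimal with constant term $\omega_P\ne0$. Then $P\ne G$, and the constant terms of $\Pi$ along $P$ are cuspidal on $L$. So they lie in a direct sum of modules
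$$M(\sigma,\lambda)=\mathrm{Ind}_{P(\mathbb A)}^{G(\mathbb A)}\big(\sigma\otimes e^\lambda\otimes\mathbb C[\mathfrak a_L]\big).$$
Here the induction is normalized, and $\sigma$ is unitary, cuspidal and trivial on $A_L$. Fix a summand $M=M(\sigma,\lambda)$ in which $\omega_P$ has a nonzero component.

*Step 1: $\operatorname{Re}\lambda$ is interior to $\mathcal P$.* Some irreducible $\pi\subset\Pi$ embeds in $M$. At an unramified place $v$, the representation $\pi_v$ is the spherical constituent of $\mathrm{Ind}(\sigma_v\otimes e^\lambda)$. Its exponent is the real part of its Satake parameter. The average of a suitable conjugate of this exponent over $W_L$ is $\operatorname{Re}\lambda$. Now apply (F1) and convexity.

*Step 2: every irreducible $(\mathfrak g,K)$-constituent of $M$ has exponent interior to $\mathcal P$.* Write $\sigma_\infty$ as the Langlands quotient for a Levi $L_1\subset L$, a tempered $\delta$ and an exponent $\mu$ in the span of the roots of $L$. By cuspidality and strong approximation, $\sigma_\infty$ is nontrivial on each simple factor of $L$. So by (F1), $\mu$ is interior to the convex hull $\mathcal P_L$ of $W_L\rho_L$. By (F3), it suffices to show that $\mu'=\mu+\operatorname{Re}\lambda$ is interior to $\mathcal P$.

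The infinitesimal character of $\delta\otimes e^{\mu+\lambda}$ consists of one $W_{L_1}$-orbit in $W\rho$ for each embedding $F\to\mathbb C$. The point $\mu'$ is the average of all the points $\Lambda$ of these orbits. In particular $\mu'\in\mathcal P$.

Suppose that some linear functional $\xi\ne0$ attains its maximum on $\mathcal P$ at $\mu'$. Then it does so at each $\Lambda$. Write $\xi=\xi_0+\xi_1$, with $\xi_0\in\mathfrak a_L$ and $\xi_1$ in the span of the coroots of $L$. Each $\Lambda$ maximizes $\xi_1$ on $W_L\Lambda$. Since $\Lambda$ is regular and integral, its $L$-dominant conjugate is $\rho_L$ plus an $L$-dominant weight. Hence $\xi_1(\Lambda)\ge\max_{\mathcal P_L}\xi_1$.

Averaging gives $\xi_1(\mu)\ge\max_{\mathcal P_L}\xi_1$, which forces $\xi_1=0$. But then $\xi(\operatorname{Re}\lambda)=\xi(\mu')=\max_{\mathcal P}\xi$, contradicting Step 1.

*Step 3: restriction to the boundary.* Let $\Pi'$ be the image of $\Pi$ in $M$. It is unitarizable and the Casimir acts by zero, so its $(\mathfrak g,K)$-cochain complex has zero differential. Thus $\omega$ gives a nonzero class in $H^r(\mathfrak g,K;\Pi')$. The module $M/\Pi'$ is a union of modules of finite length. By Step 2 and (F2), $H^{r-1}(\mathfrak g,K;M/\Pi')=0$. So the class remains nonzero in $H^r(\mathfrak g,K;M)$.

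The restriction of $[\omega]$ to the Borel–Serre faces of type $P$ is represented by $\omega_P$, and the cohomology of such a face is $H^*(Y_P;H^*(\mathfrak n))$ [Sch1, §§1–2]. By Shapiro's lemma, $H^*(\mathfrak g,K;M(\sigma,\lambda))$ is the $\sigma$-part of the cuspidal cohomology of these faces, with coefficients in the weight $-\lambda-\rho_P$ part of $H^*(\mathfrak n)$. By (F4), the direct sum of these spaces injects into the cohomology of the faces.

The point $-\rho_P$ lies on the boundary of $\mathcal P$, so $\lambda\neq-\rho_P$ by Step 1. Hence the restriction of $[\omega]$ has a nonzero component outside $H^r(Y_P;H^0(\mathfrak n))$. A class from $\widehat Y$ has no such component, since the map from the face to $\widehat Y$ factors through $Y_P$. ∎

**Proof of Theorem B.** By (F5) we may assume $s=1$.

For $\mathrm{SL}_n$, cuspidal cohomology vanishes below degree $\lfloor n^2/4\rfloor$ over $\mathbb Q$, and below degree $\binom n2$ over an imaginary quadratic field (see [Cl, §3.5]). These bounds exceed $n-1$ for $n\ge4$ and $n\ge3$ respectively. So assume that $G$ is not of type $A$.

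Let $\pi$ be cuspidal with cohomology in degree $r$. By [VZ], $\pi_\infty=A_{\mathfrak q}$ for a proper $\theta$-stable parabolic $\mathfrak q=\mathfrak m\oplus\mathfrak u$ with $\dim(\mathfrak u\cap\mathfrak p_{\mathbb C})\le r$. If $F$ is imaginary quadratic, this dimension is that of a flag variety of $G_{\mathbb C}$. Outside type $A$, every flag variety has dimension greater than $r$. So $F=\mathbb Q$.

Since $G$ is split, $\dim\mathfrak p-\dim\mathfrak k=r$. The corresponding difference for the real form of $\mathfrak m$ is at most $r-2$, because that form has a nontrivial compact central torus. Hence $\dim(\mathfrak u\cap\mathfrak k_{\mathbb C})<\dim(\mathfrak u\cap\mathfrak p_{\mathbb C})$, and so
$$\dim\mathfrak u\le2r-1 .$$
The smallest flag varieties of $G_2,F_4,E_6,E_7,E_8$ have dimensions $5,15,16,27,57$, which excludes these types. In types $B_r,C_r$ ($r\ge3$) and $D_r$ ($r\ge4$), the bound forces $\mathfrak q$ to be the stabilizer of an isotropic line, up to triality. Every element of $\mathfrak u$ then has rank at most $2$ in the standard representation.

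A cuspidal representation has a nonzero Fourier coefficient attached to a rational nilpotent $e$ that lies in no proper rational Levi subalgebra [GGS, global form of Theorem B]. By [Ma], $e$ lies in the associated variety of the annihilator of $\pi_\infty$. For $A_{\mathfrak q}$ this variety is contained in $G_{\mathbb C}\cdot\mathfrak u$. Triality is defined over $\mathbb Q$, so we may assume that $e$ has rank at most $2$.

In each case the centralizer of $e$ contains a nontrivial split torus:

* In type $C_r$ it contains $\mathrm{Sp}_{2r-4}$.
* For the orthogonal partition $(2,2,1,\dots,1)$ it contains $\mathrm{Sp}_2$.
* For the partition $(3,1,\dots,1)$ it contains the spin group of a form of Witt index at least $r-2\geq1$.

So $e$ lies in a proper rational Levi subalgebra, a contradiction. ∎

## 6. Cancellation of the invariant forms

Let $H=G_J$ for some $J\subset\Delta$. In this section $P_\Theta$ and $L_\Theta$, for $\Theta\subset J$, denote subgroups of $H$, and $\mathfrak h$, $K$ and $X$ refer to $H_\infty$. Put
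$$\Sigma^{p,q}(H)=\bigoplus_{|\Theta|=|J|-p}\mathrm{Ind}_{P_\Theta}^H\mathcal I^q(L_\Theta).$$
The alternating sum of the restriction maps is a differential of bidegree $(1,0)$.

**Proposition 6.1.** *In total degree $p+q\le|J|$, the cohomology of $\Sigma(H)$ is concentrated in bidegree $(|J|,0)$.*

We need two lemmas. Let $U=\prod_vU_v$ be the standard maximal compact subgroup of $H(\mathbb A)$. Let $\mathcal F_\Theta$ be the space of continuous $U$-finite functions on $H(\mathbb A)$ that are left invariant under $P_\Theta(F)P_{\Theta,\infty}^0$. Put $\mathcal F^p=\bigoplus_{|\Theta|=|J|-p}\mathcal F_\Theta$, with the alternating sum of inclusions as differential.

**Lemma 6.2.** *The complex $\mathcal F^\bullet$ is exact in degrees $p<|J|$.*

*Proof.* By strong approximation, functions in $\mathcal F_\Theta$ are left invariant under $G_\Theta(\mathbb A)N_\Theta(\mathbb A)$. So $\mathcal F_\Theta$ is the direct sum of the unnormalized inductions $\mathrm{Ind}_{P_\Theta(\mathbb A)}^{H(\mathbb A)}\chi$. Here $\chi$ runs over the finite order Hecke characters of the maximal torus such that $\Theta\subset J_\chi:=\{\alpha:\chi\circ\alpha^\vee=1\}$.

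The $\chi$-part of $\mathcal F^\bullet$ arises by twisting and inducing from the complex of functions on the adelic flag varieties of $L_{J_\chi}$. So it suffices to treat $\chi=1$, that is, the complex of $U$-finite functions on the spaces
$$\mathrm{Fl}_\Theta=\prod_vP_\Theta(F_v)\backslash H(F_v).$$
We do this by averaging the Solomon–Tits contraction.

In a spherical building, let $c$ be a chamber. Let $\sigma$ be a simplex, possibly empty, that is opposite to a proper face of $c$. The convex hull of $c$ and $\sigma$ is contractible. It is canonically isomorphic to a subcomplex of the Coxeter complex that depends only on the type of $\sigma$. By induction on dimension, making one choice for each type, we obtain chains $\kappa_c\sigma$ in this hull with
$$\partial\kappa_c\sigma+\kappa_c\partial\sigma=\sigma .$$

Apply the same formula at all places simultaneously. This defines $\kappa_c\sigma$, satisfying the same identity, for $c\in \mathrm{Fl}_\emptyset$ and $\sigma\in\mathrm{Fl}_\Theta$ that are opposite at every place. For fixed $\sigma$, this holds for almost every $c$ in the $U$-invariant probability measure. Set
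$$(\kappa f)(\sigma)=\int f(\kappa_c\sigma)\,dc .$$
The operator $\kappa$ commutes with $U$, so it preserves continuous $U$-finite functions. If $f$ is a cocycle of degree $p<|J|$, then $f$ is the coboundary of $\kappa f$. ∎

**Lemma 6.3.** *Let $\omega$ be an invariant form on the symmetric space of a real semisimple group, and let $Z\in\mathfrak p$. Then $\iota_Z\omega$ vanishes on the centralizer of $Z$ in $\mathfrak p$.*

*Proof.* Transfer $\omega$ and $Z$ to the compact dual. For Killing fields $Z_1,Z_2$ we have $\iota_{[Z_1,Z_2]}\omega=d\,\iota_{Z_1}\iota_{Z_2}\omega$. By semisimplicity, $\iota_Z\omega$ is exact. Restrict it to the orbit of the base point under the connected centralizer of $Z$. This orbit is a compact symmetric space, on which an exact invariant form is zero. ∎

*Proof of Proposition 6.1.* Consider the double complex
$$\mathcal C^{p,q}=C^q(\mathfrak h,K;\mathcal F^p)=\bigoplus_{|\Theta|=|J|-p}\mathrm{Ind}_{P_\Theta}^H\,\Omega^q(X)^{P^0_{\Theta,\infty}},$$
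where the equality uses strong approximation for $H$. Let $Q$ be the cokernel at the end of $\mathcal F^\bullet$. By Lemma 6.2,
$$H^k(\operatorname{Tot}\mathcal C)=H^{k-|J|}(\mathfrak h,K;Q).$$
This vanishes for $k<|J|$. For $k=|J|$ it is contained in $Q^K$, which is the image of $\mathcal F_\emptyset^K=\mathcal C^{|J|,0}$. Every element of $\mathcal C^{|J|,0}$ is a cocycle, since $P^0_{\emptyset,\infty}$ is transitive on $X$. So $\mathcal C^{|J|,0}$ spans $H^{|J|}(\operatorname{Tot}\mathcal C)$.

Define $\Sigma'$ in the same way as $\Sigma(H)$, but using invariant forms on the full orbits $L_\infty\cdot o=X_L\times A_L$. Give it zero vertical differential. Restriction of forms is a map of double complexes $\mathcal C\to\Sigma'$.

On each summand this map is induced by the surjection of relative Lie algebra cochain complexes from $P_\infty$ to $L_\infty$. A regular dominant element of $\mathfrak a_L$ acts on the kernel both invertibly and null-homotopically. So $\mathcal C\to\Sigma'$ is a quasi-isomorphism. The total cohomology of $\Sigma'$ is the direct sum of the cohomologies of its rows. Hence the proposition holds for $\Sigma'$.

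Restriction to $X_L$ is a map of complexes $\Sigma'\to\Sigma(H)$. It has a section, given by pulling back along $X_L\times A_L\to X_L$. The image of the section consists of the forms killed by contraction with $\mathfrak a_L$. For $L'\subset L$ we have $\mathfrak a_{L'}=\mathfrak a_L\oplus(\mathfrak a_{L'}\cap\operatorname{Lie}L^{\rm der}_\infty)$. So Lemma 6.3, applied to $L^{\rm der}_\infty$, shows that the section is a map of complexes. Thus $\Sigma(H)$ is a direct summand of $\Sigma'$. ∎

## 7. Proof of Theorem A

Let $\Gamma$ be neat. Let $Y_I$ be the union of the strata of type $I$, and $\widehat Y_I$ its closure. The sequence
$$0\to j_!\mathbb C\to\mathbb C_{\widehat Y}\to\bigoplus_{|I|=r-1}\mathbb C_{\widehat Y_I}\to\dots\to\mathbb C_{\widehat Y_\emptyset}\to0\tag{4}$$
is exact, since its stalk at a boundary point is the augmented cochain complex of a simplex. In the limit over $\Gamma$ we obtain a $G(F)$-equivariant spectral sequence
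$$E_1^{p,q}=\bigoplus_{|I'|=r-p}\mathrm{Ind}_{P_{I'}}^Gh^q(L_{I'})\ \Longrightarrow\ \varinjlim H_c^{p+q}(Y).$$
By Poincaré and Borel–Serre duality, its abutment in degree $r$ is $\mathcal M$.

**Filtering $E_1$.** Use the decomposition (3). Let $\Phi_mh(L_{I'})$ be spanned by the tensors whose factors lie in $\mathcal I(G_C)$ outside a set of components $C$ of total size at most $m$. By Proposition 4.1, these subspaces define subcomplexes $\Phi_mE_1$.

Put $u_I=\bigotimes_C h(G_C)/\mathcal I(G_C)$, the product being over the components of $I$. By Proposition 5.1, $u_I$ vanishes in degrees below $|I|$, and equals $c_I$ in degree $|I|$.

The summands of $\Phi_m/\Phi_{m-1}$ are indexed by pairs $I\subset I'$, where $I$ is a union of components of $I'$ and $|I|=m$. Equivalently, $I'=I\cup\Theta$ with $\Theta\subset I^\perp$. Deleting a root of $I$ lowers the filtration. So the differential on $\Phi_m/\Phi_{m-1}$ only deletes roots of $\Theta$, and this complex is a direct sum over $I$.

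Fix $I$, and put $J=I^\perp$ and $Q=P_{I\cup J}$. For $\Theta\subset J$ we have
$$X_{L_{I\cup\Theta}}=X_{G_I}\times\mathfrak e_{L_{I\cup J}}\times X_{L_\Theta\cap G_J}.$$
Also $Q(F)=P_{I\cup\Theta}(F)\,G_J(F)$. Since product subgroups are cofinal, restricting functions to $G_J(F)$ identifies $\mathrm{Ind}_{P_{I\cup\Theta}}^Q\mathcal I(L_\Theta\cap G_J)$ with the $\Theta$-term of $\Sigma(G_J)$. So the $I$-summand of $\Phi_m/\Phi_{m-1}$ is
$$\mathrm{Ind}_Q^G\Big(u_I\otimes\Lambda\mathfrak e^*_{L_{I\cup J}}\otimes\Sigma(G_J)\Big),\tag{5}$$
shifted to the right by $r-|I|-|J|$ columns.

By Proposition 6.1, the complex (5) has no cohomology in total degree below
$$(r-|I|-|J|)+|I|+|J|=r .$$
In total degree $r$ its cohomology lies in bidegree $(r-m,m)$, where it is the cokernel $S_I$.

The long exact sequences of the filtration now show that $E_2^{p,q}=0$ for $p+q<r$. They also show that the natural projection
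$$E_2^{r-m,m}\longrightarrow\bigoplus_{|I|=m}S_I\tag{6}$$
is injective. (The projection is defined because column $r-m$ lies in $\Phi_m$, and $E_1/\Phi_m$ has no cohomology in total degree $r-1$.) No higher differential enters total degree $r$, so $E_\infty^{r-m,m}\subset E_2^{r-m,m}$.

**Every class survives.** Let $|I|=m$. The extension by zero of $\mathbb C_{Y_I}$ is a subsheaf of $\mathbb C_{\widehat Y_I}$ that is killed by the differential of (4). So the image of $H^m_c(Y_I)$ in $E_1^{r-m,m}$ consists of permanent cycles. By Proposition 5.1 and the Künneth formula, in the limit this image contains $\mathrm{Ind}_{P_I}^Gc_I$. Therefore (6) restricts to an isomorphism
$$E_\infty^{r-m,m}\cong\bigoplus_{|I|=m}S_I .$$
This gives the filtration of $\mathcal M$.

**The first step is dual to LS.** The $\Gamma$-invariants of the row $q=0$ form the augmented cochain complex of $\Gamma\backslash\mathcal T$. So $S_\emptyset^\Gamma=\widetilde H^{r-1}(\Gamma\backslash\mathcal T)$.

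Pull (4) back to the Borel–Serre bordification $\overline X$. Its closed faces are contractible, so the spectral sequence becomes the augmented cochain complex of $\mathcal T$. This is the Borel–Serre identification $H^r(\overline X,\partial\overline X)=\mathrm{Hom}(\mathrm{St},\mathbb C)$. Hence $S_\emptyset^\Gamma\to\mathcal M^\Gamma$ is pullback of cochains along $\mathcal T\to\Gamma\backslash\mathcal T$, which is dual to LS.

**The dimension.** By Proposition 6.1, the row $q=|I|$ of (5) is a resolution of $S_I$ by the modules $\mathrm{Ind}_{P_{I\cup\Theta}}^Gc_I$. Taking $\Gamma$-invariants and Euler characteristics gives (1). ∎

## 8. Proofs of the corollaries

Let $K_{\mathfrak b}\subset G(\mathbb A_f)$ and $U_{\mathfrak b}\subset\mathbb A_f^\times$ be the principal congruence subgroups of level $\mathfrak b$. By strong approximation,
$$P_I(F)\backslash G(F)/\Gamma(\mathfrak b)=P_I(F)\backslash G(\mathbb A_f)/K_{\mathfrak b}.$$
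This set maps onto $P_I(\mathbb A_f)\backslash G(\mathbb A_f)/K_{\mathfrak b}\cong(G/P_I)(\mathcal O/\mathfrak b)$. Strong approximation for $G_IN_I$ identifies each fibre with $(F^\times\backslash\mathbb A_f^\times/U_{\mathfrak b})^{r-|I|}$. So the number of double cosets is
$$h_{\mathfrak b}^{\,r-|I|}\,|(G/P_I)(\mathcal O/\mathfrak b)|.\tag{7}$$

**Corollary C.** By Theorem B, $c_I=0$ for $I\neq\emptyset$. So $\mathcal M=S_\emptyset$, and LS is an isomorphism. Now substitute (7) into (1). ∎

**Corollary D.** Here $h_{(N)}=\varphi(N)/2$. The double coset representatives can be taken in $G(\mathbb Z)$, which normalizes $\Gamma(N)$. Since $N\ge3$, the image of $P_{I'}\cap\Gamma(N)$ in $L_{I'}$ is the product of the level $N$ subgroups of its simple factors. So every summand of (1) belonging to $(I,\Theta)$ has dimension $\prod_{C\subset I}s_C$.

Grouping the terms by $I'=I\cup\Theta$ gives the first formula. For $\mathrm{SL}_n$, subsets of $\Delta$ correspond to compositions of $n$. Separating off the first block and using Theorem B gives the recursion. ∎

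**Corollary E.** Flags with $k$ blocks form $k$ orbits under $\Gamma_0(p)$, indexed by the block in which the fixed line first appears modulo $p$. The Levi quotient of the stabilizer has level one in all the other blocks.

The term $I=\emptyset$ of (1) is $\sum_\Theta(-1)^{|\Theta|}(n-|\Theta|)$, which is zero for $n\ge3$.

The groups $\mathrm{SL}_2(\mathbb Z)$ and $\mathrm{SL}_3(\mathbb Z)$ have no cuspidal cohomology with trivial coefficients. So a nonempty $I$ contributes only if it is a single block of size $2$ or $3$, and only through the orbit indexed by that block. If $I\ne\Delta$, the stabilizer projects onto the full stabilizer of a line modulo $p$ in $\mathrm{GL}_2(\mathbb Z)$ or $\mathrm{GL}_3(\mathbb Z)$. In all cases the invariants have dimension $g_0$ or $s_0$ respectively, independently of $\Theta$.

Hence the sum over $\Theta$ vanishes unless $I^\perp=\emptyset$. The remaining sets $I$ are:

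* $\{1\}$, $\{2\}$ and $\{1,2\}$ for $n=3$;
* $\{2\}$, $\{1,2\}$ and $\{2,3\}$ for $n=4$;
* $\{2,3\}$ for $n=5$.

There are none for $n\ge6$. ∎
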